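\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\vol}{\operatorname{vol}}

\title[Quasi-ergodicity for weakly interacting particles]{The quasi-ergodic hypothesis for infinitely many weakly interacting particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider infinitely many particles with summable masses on a closed Riemannian manifold, coupled all-to-all by a smooth pair potential. Suppose that the geodesic flow has a horseshoe and that the potential is generic. We prove that, for every choice of masses and every nonzero coupling constant, the flow is topologically mixing on its energy shells, at all high energies and at almost all others. This applies to systems which have full-dimensional KAM tori. The proof rests on a finite-dimensional theorem: one additional body of small mass $\mu$ can drive an $n$-body system across its whole energy level in time $O(1/\mu)$.
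\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The quasi-ergodic hypothesis of the Ehrenfests, Fermi and Birkhoff asserts that a typical Hamiltonian system has a dense orbit on a typical energy surface. It is the part of Boltzmann's ergodic hypothesis that KAM theory leaves standing (see the introductions of \cite{GK,GT17}). We study it for systems of infinitely many particles with finite total mass and finite energy,
\begin{equation}\label{eq:H}
H=\frac12\sum_i m_i|v_i|^2+U(x),\qquad U(x)=\sum_i m_iW(x_i)+\varepsilon\sum_{i<j}m_im_jV(x_i,x_j).
\end{equation}

Dolgopyat, Fayad and Paradela \cite{DFP} constructed full-dimensional invariant tori for analytic systems of this kind when the masses decay exponentially and $\varepsilon$ is small. Cong, Ding, Zhang and Zhao \cite{CDZZ} have since treated a slower decay. It is argued in \cite{DFP} that these tori are exceptional, which leaves open what the other orbits do. They might respect hidden conservation laws inherited from the uncoupled system, or they might be constrained by the energy alone.

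We prove that the second alternative holds for a generic metric and a generic pair potential. The genericity condition does not involve the masses, the background potential $W$ or the coupling constant.

\subsection{Main results}
Let $M$ be a closed connected smooth Riemannian manifold of dimension $d\ge2$, isometrically embedded in some $\R^D$. The state of particle $i$ is $z_i=(x_i,v_i)\in TM\subset\R^{2D}$. Throughout,
\[
m_i>0,\qquad \sum_i m_i<\infty,\qquad W\in C^\infty(M),\qquad V\in\mathcal V,
\]
where $\mathcal V$ is the Fr\'echet space of smooth symmetric functions on $M\times M$ which vanish on the diagonal.

\subsection*{Admissible interactions}
A \emph{heteroclinic family} is a set $\Gamma$ of hyperbolic periodic orbits of the geodesic flow on the unit tangent bundle $SM$, such that there is a transverse heteroclinic orbit from each of them to each other one. The periodic orbits of a horseshoe form such a family. For $\gamma\in\Gamma$, let $V_\gamma(x)$ be the arclength average of $V(x,\cdot)$ over $\gamma$. This is the potential of a unit mass spread along $\gamma$.

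\begin{defn}\label{def:adm}
The potential $V$ is \emph{admissible} if, for some heteroclinic family $\Gamma$, no nonzero distribution with finite support in $M$ annihilates both the constants and all the differences $V_\gamma-V_{\gamma'}$, $\gamma,\gamma'\in\Gamma$.
\end{defn}

\subsection*{Mixing on energy shells}
A \emph{slow weight} is a sequence $1\le w_i\to\infty$ such that $\sum_im_ie^{Cw_i}<\infty$ for every $C$. Slow weights exist for all summable masses, and they may tend to infinity as slowly as we like. Put
\[
\mathcal X_w=\{Z=(z_i)\in(TM)^{\N}\colon |v_i|=o(w_i)\},\qquad \operatorname{dist}(Z,Z')=\sup_i\frac{|z_i-z_i'|}{w_i}.
\]
This is a complete separable space on which \eqref{eq:H} generates a continuous flow $\Phi^t$ (Lemma \ref{lem:flow}). The states with bounded velocities, which are those considered in \cite{DFP}, are dense in it.

Given $E\in\R$ and a connected component $\mathcal C$ of the Hill region $\{U<E\}\subset M^\N$ (product topology), the \emph{energy shell} $\Sigma(E,\mathcal C)$ is the closure in $\mathcal X_w$ of $\{H=E,\ x\in\mathcal C\}$. It is invariant. For $E>\max U$ it is the whole level $\{H=E\}$.

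\begin{thmx}[Quasi-ergodicity]\label{thm:A}
Let $V$ be admissible, let $\varepsilon\neq0$, and let the masses be arbitrary and summable. There is a meager set $\mathcal E\subset[\min U,\max U]$ of measure zero such that, for every slow weight and every $E\notin\mathcal E$, the flow is topologically mixing on each shell $\Sigma(E,\mathcal C)$. That is, for all nonempty open subsets $A,A'$ of the shell,
\[
\Phi^T(A)\cap A'\neq\emptyset\qquad\text{for all sufficiently large }T.
\]
In particular, a residual set of points of the shell have a dense forward orbit.
\end{thmx}

\begin{cor}[Energy cascade]\label{cor:cascade}
On each of these shells, a residual set of solutions satisfy
\[
\limsup_{t\to+\infty}\ \tfrac12m_i|v_i(t)|^2=E-\inf_{\mathcal C}U\qquad\text{for every }i,
\]
and are unbounded in $\mathcal X_w$. Every continuous first integral is constant on the shell, and no nonempty compact invariant subset of it is Lyapunov stable.
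\end{cor}

Thus each particle, however light, repeatedly collects almost all of the available energy. The next theorem is stated in the unweighted supremum norm. It shows that a single light particle is enough to rearrange all the others.

\begin{thmx}[Rearrangement by one particle]\label{thm:B}
Let $V$ be admissible and $\varepsilon\ne0$. Let $Z^-,Z^+$ be states with bounded velocities and the same energy $E$, whose configurations lie in the same component of $\{U<E\}$. For every $\rho>0$ there is $C$ such that, for every sufficiently large $j$ and every $T\ge C/m_j$, some solution satisfies
\[
\sup_{i\neq j}|z_i(0)-z_i^-|<\rho,\qquad \sup_{i\neq j}|z_i(T)-z_i^+|<\rho,\qquad |v_j(0)|,\ |v_j(T)|\le C.
\]
\end{thmx}

\subsection*{The hypothesis is generic}

\begin{thmx}\label{thm:C}
\begin{enumerate}
\item If the geodesic flow has a horseshoe, then the admissible potentials are residual in $\mathcal V$. If moreover $M$ is a torus, they are also residual among the entire potentials in $\mathcal V$.
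\item If $M$ has negative curvature, then the softened Newtonian potential $V(x,y)=1-(1+|x-y|^2)^{-1/2}$ is admissible.
\end{enumerate}
\end{thmx}

By a theorem of Contreras \cite{Co}, on every closed manifold of dimension at least two the smooth metrics with a horseshoe are open and dense in the $C^2$ topology. In Section \ref{sec:ex} we give analytic metrics on $\mathbb T^2$, close to the flat one, to which both \cite{DFP} and Theorem \ref{thm:A} apply. There a generic orbit accumulates on every point of every full-dimensional KAM torus of its energy level. We also give an example which is integrable for $\varepsilon=0$.

\begin{rem}
The results are topological, and we make no claim about almost every orbit. They do not cover flat metrics, $d=1$, or the Euclidean central force examples of \cite{DFP}. Nor do they give instability in the unweighted supremum norm, because of the one exceptional particle in Theorem \ref{thm:B}.
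\end{rem}

\subsection{Organization of the article}
\begin{itemize}
\item \textbf{Finitely many bodies.} Section \ref{sec:not} fixes notation and Section \ref{sec:fin} states the finite-dimensional theorem.
\item \textbf{Comparison.} Section \ref{sec:comp} discusses earlier work and the difficulties of the proof.
\item \textbf{Diffusing orbits.} Sections \ref{sec:control}--\ref{sec:measure} prove the finite-dimensional theorem.
\item \textbf{Infinitely many particles.} Section \ref{sec:inf} proves Theorems \ref{thm:A} and \ref{thm:B}.
\item \textbf{Applications.} Section \ref{sec:ex} proves Theorem \ref{thm:C} and presents the examples.
\end{itemize}

\section{Notation, phase space and clusters}\label{sec:not}

\subsection{Notation}
Distances and differences of points are taken in the ambient Euclidean spaces. We write $a\lesssim b$ or $a=O(b)$ for $|a|\le Cb$, and $a\asymp b$ when $a\lesssim b\lesssim a$.

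Since $V$ is symmetric and vanishes on the diagonal, $\nabla_1V(x,x)=0$. The equations of motion can therefore be written as
\begin{equation}\label{eq:newton}
\nabla_t\dot x_i=-\nabla\mathcal U_x(x_i),\qquad \mathcal U_x=W+\varepsilon\sum_jm_jV(\cdot,x_j).
\end{equation}
All the particles move in the same field.

\subsection{Phase space}
If $r_i=\sum_{j\ge i}m_j$, then $\sum m_ir_i^{-1/2}<\infty$. Hence $w_i=\sqrt{\log(e+1/r_i)}$ is a slow weight, and so is any smaller sequence $1\le w_i'\to\infty$. The following lemma is proved in Appendix \ref{app}.

\begin{lem}\label{lem:flow}
For every slow weight, \eqref{eq:newton} defines a continuous flow on $\mathcal X_w$ which preserves $H$ and each shell $\Sigma(E,\mathcal C)$.
\end{lem}

\subsection{Clusters}\label{sec:clusters}
We write $H_n$ for the Hamiltonian \eqref{eq:H} with $n$ bodies, defined on $\mathcal P=(TM)^n$. Partition $\N$ into $n$ classes. By \eqref{eq:newton}, the states for which $z_i$ depends only on the class of $i$ form an invariant set. On this set the dynamics and the energy are those of $n$ bodies, whose masses are the total masses of the classes.

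The \emph{$n$-th truncation} is the system given by the partition $\{1\},\dots,\{n-1\},\{n,n+1,\dots\}$. We let $\mathcal E$ be the union over $n$ of the sets of critical values of the corresponding Hamiltonians $H_n$. These are the critical values of smooth functions on the compact manifolds $M^n$. By Sard's theorem, $\mathcal E$ is a countable union of compact null subsets of $[\min U,\max U]$. For analytic data it is countable.

\section{Main result for finitely many bodies}\label{sec:fin}

\begin{thm}\label{thm:fin}
Let $V$ be admissible, $\varepsilon\ne0$, $n\ge1$ and $\bar m\in(0,\infty)^n$. Let $E$ be a regular value of the $n$-body Hamiltonian with masses $\bar m$, let $\Sigma$ be a connected component of that level, and let $\rho>0$. There exist $C,\mu_0>0$ with the following property. Suppose that
\[
0<\mu<\mu_0,\qquad |m-\bar m|<\mu_0,\qquad z^-,z^+\in\Sigma,\qquad T\ge C/\mu.
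\]
Then the system of $n+1$ bodies with masses $m_1,\dots,m_n,\mu$ has a solution of energy $E$ for which the state $z(t)$ of the first $n$ bodies and the position $y(t)$ of the last one satisfy:
\begin{enumerate}
\item $|z(0)-z^-|<\rho$ and $|z(T)-z^+|<\rho$;
\item $|\dot y(0)|\le C$ and $|\dot y(T)|\le C$;
\item the Hausdorff distance between $z([0,T])$ and $\Sigma$ is less than $\rho$.
\end{enumerate}
\end{thm}

Nothing is assumed about the dynamics on $\Sigma$. By (2), the light body starts and ends with energy $O(\mu)$.

\begin{rem}
The time $1/\mu$ is optimal. The light body perturbs the vector field of the others by $O(\mu)$. So if the $n$-body system has a smooth first integral which is not constant on $\Sigma$, changing it by a fixed amount takes time at least $c/\mu$.
\end{rem}

\section{Earlier work and main difficulties}\label{sec:comp}

For nearly integrable systems in finite dimension, results towards the quasi-ergodic hypothesis include drift of the actions \cite{KZ}, orbits accumulating on a large set of KAM tori \cite{GK}, and specially built examples \cite{FS,NP}. On lattices, transfer of energy along prescribed paths was obtained for suitable couplings of pendula in \cite{KLS,GG}. We do not know of an earlier proof of transitivity on whole energy levels for a system of the form \eqref{eq:H}.

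The basic mechanism we use is Mather's. A fast particle that switches between hyperbolic closed geodesics can draw energy from a time-dependent potential \cite{BT,DLS,GT08,GL}. In those works the forcing is prescribed. Br\"annstr\"om and Gelfreich \cite{BG}, and the same authors with De Simone \cite{BSG}, showed that such switching in a fast subsystem can steer slow variables. These two papers are the closest to ours, and the symbolic description in Section \ref{sec:itin} follows \cite{GT08,BG}. The use of conservation of volume to obtain controllability is classical \cite{Lo}. Iterated function systems, recurrence and control theory are applied to Hamiltonian instability in \cite{NP,GLS,Pa}.

In our setting the light body, when it runs along $\gamma$, acts on the others through the potential $\mu V_\gamma$. We treat the choice of $\gamma$ as a control. There are three difficulties.

\begin{itemize}
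\item \emph{The control is much weaker than the drift.} It has size $\mu$, while the heavy system moves at speed one and may be chaotic. Errors have to be corrected by feedback for a time $1/\mu$. When the light body has speed $\beta$, we realize a prescribed control with relative error $\beta^{-2/3}$.
\item \emph{The heavy system is not controllable.} No external field separates two bodies with the same position and velocity, and the uncontrolled motion may pass arbitrarily close to such states. We show that the set where feedback fails has measure $O(\beta^{-21/10})$.
\item \emph{The light body starts with almost no energy.} It needs a time of order $\beta^2$ to reach speed $\beta$, and during this time its precision is poor. Since $21/10>2$, the total measure lost during the acceleration is small. At full speed $\beta\asymp\mu^{-1/2}$, the reachable set loses volume $O(\mu^{21/20})$ per unit time, while an isoperimetric inequality makes it gain volume of order $\mu$.
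\end{itemize}

\section{The control system}\label{sec:control}

In Sections \ref{sec:control}--\ref{sec:measure} we prove Theorem \ref{thm:fin}. We absorb $\varepsilon$ into $V$, which does not affect admissibility. Constants may depend on $M,W,V,\bar m,E,\rho$. They are uniform in $(m,\mu)$ near $(\bar m,0)$ and in a time step $h\in[1,2]$.

\subsection{Choice of the closed geodesics}

\begin{lem}\label{lem:interp}
There exist $\gamma_0,\dots,\gamma_R\in\Gamma$ with the following property. Let $\bar V$ be the mean of the functions $V_{\gamma_l}$ and let $g_l=V_{\gamma_l}-\bar V$. For all $x_i\in M$ and $p_i\in T_{x_i}M$, the functional $\Lambda(f)=\sum_{i=1}^n\langle p_i,\nabla f(x_i)\rangle$ satisfies
\begin{align}
|\Lambda(f)|&\lesssim\|f\|_{C^{2n}}\max_l|\Lambda(g_l)|,\label{eq:int1}\\
|p_i|\prod_{j\ne i}|x_i-x_j|&\lesssim\max_l|\Lambda(g_l)|\qquad(1\le i\le n).\label{eq:int2}
\end{align}
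\end{lem}

\begin{proof}
Extend $f$ to $\R^D$ by a bounded linear extension operator. Let $q_0,\dots,q_{2n-1}$ list each $x_i$ twice. The Kergin polynomial
\[
x\mapsto\sum_{k=0}^{2n-1}\int_{\{s_j\ge0,\ s_1+\dots+s_k\le1\}}D^kf\Big(q_0+\sum_{j=1}^ks_j(q_j-q_0)\Big)[x-q_0,\dots,x-q_{k-1}]\,ds
\]
has the same value and gradient as $f$ at each $x_i$ \cite{Ke,MM}. Its coefficients are $O(\|f\|_{C^{2n}})$, uniformly in the points. Hence
\begin{equation}\label{eq:kergin}
|\Lambda(f)|\lesssim\|f\|_{C^{2n}}\|\Lambda\|,
\end{equation}
where $\|\Lambda\|$ is the norm of $\Lambda$ on the finite-dimensional space of polynomials of degree less than $2n$.

The family $\Gamma$ is countable, and admissibility forces it to be infinite. Enumerate it as $\gamma_0,\gamma_1,\dots$. Suppose that for every $R$ there is a functional $\Lambda_R$ of the above form with $\|\Lambda_R\|=1$ and $|\Lambda_R(V_{\gamma_l}-V_{\gamma_0})|\le1/R$ for $l\le R$. Along a subsequence the points converge and, by \eqref{eq:kergin}, $\Lambda_R$ converges weakly to a distribution. The limit is supported on at most $n$ points and is nonzero on polynomials. It annihilates the constants and all $V_\gamma-V_{\gamma'}$, contrary to Definition \ref{def:adm}. Thus $\|\Lambda\|\lesssim\max_l|\Lambda(g_l)|$ for some $R$, which gives \eqref{eq:int1}.

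For \eqref{eq:int2}, choose a unit vector $e\in\R^D$ with $|e\cdot p_i|\gtrsim|p_i|$ and $|e\cdot(x_i-x_j)|\gtrsim|x_i-x_j|$ for all $j$. This is possible because $n$ thin slabs do not cover the sphere. Apply \eqref{eq:int1} to $f(x)=P(e\cdot x)$, where $P(0)=0$ and $P'(s)=\prod_{j\ne i}(s-e\cdot x_j)$. For this function $\Lambda(f)=(e\cdot p_i)\prod_{j\ne i}e\cdot(x_i-x_j)$.
\end{proof}

\subsection{The reference flow}
Let $X$ be the vector field of the $n$-body system on $\mathcal P$. For $f\in C^\infty(M)$ let $Y_f$ be the vertical field $\dot x_i=0$, $\dot v_i=-\nabla f(x_i)$. We denote by $\phi^t$ the flow of $X+\mu Y_{\bar V}$. It preserves the product Liouville measure $\vol$ and the Hamiltonian
\[
\mathcal H(z)=H_n(z)+\mu\sum_im_i\bar V(x_i).
\]
Let $\mathcal S$ be the component of $\{|\mathcal H-E|\le4\eta\}$ containing $\Sigma$, and put
\[
\Sigma_e=\mathcal S\cap\{\mathcal H=E-e\}.
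\]
We fix $\eta>0$ so small that, for small $\mu_0$, the set $\mathcal S$ contains no critical point of $\mathcal H$ and each $\Sigma_e$, $|e|\le4\eta$, is connected and within Hausdorff distance $\rho/4$ of $\Sigma$. We write $\vol=\int\vol_e\,de$, where $\vol_e$ is the invariant measure on $\Sigma_e$.

Controllability is measured by the function
\[
\kappa(z)=\min_i\prod_{j\ne i}|z_i-z_j|\qquad(\kappa=1\text{ if }n=1).
\]

\begin{lem}\label{lem:sep}
For $z\in\mathcal S$ and $|t|\le2$ we have $\kappa(\phi^tz)\asymp\kappa(z)$. Moreover, there is a finite family of intervals in $[0,1]$ such that, for each $z\in\mathcal S$, one of them, $J$, satisfies
\[
\min_i\prod_{j\ne i}|x_i(t)-x_j(t)|\gtrsim\kappa(z)\qquad(t\in J)
\]
along the orbit $\phi^tz$.
\end{lem}

\begin{proof}
All the $z_i(t)$ solve the same time-dependent Lipschitz equation. So $|z_i(t)-z_j(t)|\asymp r:=|z_i-z_j|$, which proves the first claim. It also follows that
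\[
x_i(t)-x_j(t)=\zeta_0+t\zeta_1+O(rt^2),\qquad|\zeta_0|^2+|\zeta_1|^2=r^2.
\]
Let $0\le t\le\tau\le1/2$. If $|\zeta_1|\le r/2$, then $|\zeta_0+t\zeta_1|\ge r/2$. Otherwise $|\zeta_0+t\zeta_1|\ge r|t-t_*|/2$ for some $t_*$. Divide $[0,\tau]$ into $3n^2$ intervals of length $\ell=\tau/(3n^2)$. One of them is at distance at least $\ell$ from the points $t_*$ of all the pairs. On it, $|x_i(t)-x_j(t)|\ge r\ell/2-Cr\tau^2\ge r\ell/4$ for all pairs, once $\tau$ is a small constant.
\end{proof}

\subsection{Exchange of energy}
For $z\in\mathcal S$ and $0\le t\le h$ put
\[
\xi_l(t)=D\phi^{h-t}\,Y_{g_l}(\phi^tz)\in T_{\phi^hz}\mathcal P,\qquad
\pi_l(t)=d\mathcal H(\xi_l(t))=-\sum_im_i\langle v_i(t),\nabla g_l(x_i(t))\rangle.
\]
Note that $\sum_l\xi_l=0$ and $\sum_l\pi_l=0$.

The functions $\pi_l$ cannot all vanish identically. If they did, \eqref{eq:int1} with $p_i=m_iv_i(t)$ would show that the measure $\sum m_i\delta_{x_i(t)}$ is constant in time. Each $x_i(t)$ would then stay in a finite set, and $z$ would be an equilibrium. By compactness, the functions
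\[
a_l(t)=-\pi_l(t)\Big/\int_0^h\sum_k\pi_k(s)^2\,ds
\]
are smooth in $(t,z)$, with uniformly bounded derivatives. This is a normalized form of the damping feedback of Jurdjevic and Quinn \cite{JQ}. Define a smooth vector field $Q$ on $\mathcal S$ by
\[
Q(\phi^hz)=\int_0^h\sum_la_l(t)\xi_l(t)\,dt.
\]
Then $d\mathcal H(Q)=-1$. Hence the flow $\psi^s$ of $Q$ maps $\Sigma_e$ onto $\Sigma_{e+s}$, and it distorts the measures on these levels by a factor at most $\exp(C|s|)$.

\subsection{Controls with few switches}

\begin{lem}\label{lem:control}
There are $c_1,\sigma_*,K_0>0$ such that the following holds. Let $z\in\mathcal S$, let $K\ge K_0$ be an integer, let $|\sigma|\le\sigma_*$, and let $\zeta\in T_{\phi^hz}\mathcal P$ with $|\zeta|\le2c_1\kappa(z)$. Then some step function $l\colon[0,h]\to\{0,\dots,R\}$ with $O(K)$ jumps satisfies
\[
\int_0^h\xi_{l(t)}(t)\,dt=\sigma Q(\phi^hz)+\zeta+O(K^{-2}).
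\]
\end{lem}

\begin{proof}
Divide $[0,h]$ into $K$ equal cells with midpoints $\tau_k$, and consider the convex set
\[
\mathcal Z=\Big\{\frac hK\sum_{k,l}\alpha_{kl}\,\xi_l(\tau_k)\colon\ \alpha_{kl}\ge0,\ \sum_l\alpha_{kl}=1\Big\}.
\]
Every point of $\mathcal Z$ is attained up to $O(K^{-2})$ by a step function with $O(K)$ jumps. Indeed, in the $k$-th cell let $\{l(t)=l\}$ be a pair of intervals of total length $\alpha_{kl}h/K$, placed symmetrically about $\tau_k$. The linear Taylor terms cancel, so the error is $O(K^{-3})$ per cell.

We claim that $\mathcal Z$ contains the ball of radius $4c_1\kappa(z)$ about the origin. Let $\lambda$ be a unit covector at $\phi^hz$. Let $p(t)=(p_i(t))$ represent the restriction of $(D\phi^{h-t})^*\lambda$ to the vertical space at $\phi^tz$, so that
\[
\lambda(\xi_l(t))=-\sum_i\langle p_i(t),\nabla g_l(x_i(t))\rangle.
\]
Take $J$ from Lemma \ref{lem:sep}. If $p$ vanished on $J$, then $(D\phi^{h-t})^*\lambda$ would annihilate the vertical fields and, by differentiation in $t$, their brackets with $X+\mu Y_{\bar V}$. These span the tangent space, because the equation is of second order. So $p$ does not vanish identically on $J$, and by compactness $\int_J|p|\gtrsim1$. Using $\sum_l\xi_l=0$, then \eqref{eq:int2} and Lemma \ref{lem:sep}, we get for $K\ge K_0$
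\[
\max_{\mathcal Z}\lambda=\frac hK\sum_k\max_l\lambda(\xi_l(\tau_k))\ge\frac h{RK}\sum_k\max_l|\lambda(\xi_l(\tau_k))|\gtrsim\frac{\kappa(z)}K\sum_{\tau_k\in J}|p(\tau_k)|\gtrsim\kappa(z).
\]
This proves the claim, so $2\zeta\in\mathcal Z$.

If $\sigma_*$ is small, the weights $\alpha_{kl}=\frac1{R+1}+2\sigma a_l(\tau_k)$ are allowed. By the midpoint rule they give a point of $\mathcal Z$ within $O(K^{-2})$ of $2\sigma Q(\phi^hz)$. The average of this point and $2\zeta$ lies in $\mathcal Z$, and the lemma follows.
\end{proof}

\section{Shadowing by the light body}\label{sec:shadow}

The following pseudo-orbits are the ones that we can turn into true orbits. The large constant $\beta_*$ is fixed in the proof of Proposition \ref{prop:shadow}.

\begin{defn}
A \emph{chain} is a sequence $z^\nu\in\Sigma_{e_\nu}$, $0\le\nu\le N$, with $0<e_\nu\le3\eta$ and $\beta_\nu:=(2e_\nu/\mu)^{1/2}\ge\beta_*$, such that for $\nu<N$
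\begin{equation}\label{eq:chain}
\kappa(z^\nu)\ge\beta_\nu^{-3/5},\qquad|z^{\nu+1}-\psi^{\mu\sigma_\nu}\phi^hz^\nu|\le c_1\mu\,\kappa(z^\nu)
\end{equation}
for some $|\sigma_\nu|\le\sigma_*$.
\end{defn}

\begin{prop}\label{prop:shadow}
If $\beta_*$ is large and $\mu_0$ is small, then for every chain the $(n+1)$-body system has a solution of energy $E$ with
\[
|z(\nu h+t)-\phi^tz^\nu|\lesssim\mu\quad(0\le t\le h),\qquad|\dot y(\nu h)|^2=\beta_\nu^2+O(1)
\]
for $0\le\nu\le N$. The constants do not depend on $N$.
\end{prop}

\subsection{Itineraries}\label{sec:itin}
We use the standard cross form of the Poincar\'e maps near a transverse heteroclinic network (Shilnikov \cite{Sh}; see also \cite{GT08,BG}). Let $B$ be the closed unit ball of $\R^{d-1}$, and give $B\times B$ the maximum of the two norms.

\begin{lem}\label{lem:cross}
There exist $\theta\in(0,1)$ and local sections $S_l\subset SM$ with coordinates $(u,s)$, centred at a point of $\gamma_l$ and ranging over a neighbourhood of $B\times B$, with the following property. For all $l,l'$ there is a smooth Poincar\'e map $(u,s)\mapsto(u',s')$ of the geodesic flow, from an open subset of $S_l$ to $S_{l'}$, such that:
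\begin{itemize}
\item $(u,s)\mapsto(u',s)$ is a diffeomorphism onto a neighbourhood of $B\times B$;
\item the resulting map $\Psi_{ll'}\colon(u',s)\mapsto(u,s')$ is $\theta$-Lipschitz on $B\times B$ and sends this set into its interior;
\item for $l=l'$ the Poincar\'e map is the first return along $\gamma_l$.
\end{itemize}
\end{lem}

For $l=l'$ this is hyperbolicity in adapted coordinates. For $l\ne l'$ one composes the passage along a transverse heteroclinic orbit with many turns around $\gamma_l$ and $\gamma_{l'}$.

Describe the light body by its direction $\omega=(y,\dot y/|\dot y|)\in SM$ and by the number $b>0$ with $b^2/2=|\dot y|^2/2+\mathcal U_x(y)$. The total energy is $H_n(z)+\mu b^2/2$. With $\upsilon=|\dot y|=(b^2-2\mathcal U_x(y))^{1/2}$, the equations are
\begin{equation}\label{eq:full}
\dot z=X(z)+\mu Y_{V(\cdot,y)}(z),\qquad\dot b=\frac1b\sum_im_i\langle v_i,\nabla_1V(x_i,y)\rangle,\qquad\dot\omega=\upsilon G(\omega)+\frac1\upsilon G_1(z,\omega).
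\end{equation}
Here $G$ generates the geodesic flow, and $G_1$ is the vertical lift of the component of $-\nabla\mathcal U_x(y)$ normal to $\dot y$.

It is convenient to modify these equations outside the region of interest. We cut off all functions of $z$ outside a compact neighbourhood of $\mathcal S$ and extend them to $\R^{2nD}$ with compact support. On the right-hand sides we replace $b$ by a smooth $1$-Lipschitz function $\hat b$ of $b$, with $\hat b\ge b_*/2$ everywhere and $\hat b=b$ for $b\ge b_*$. Here $b_*$ is a large constant.

The slow variable $\chi=(z,b,t)$ now ranges over a Euclidean space. With the arclength of $y$ as independent variable, the equations read
\[
\omega'=G(\omega)+O(\hat b^{-2}),\qquad\chi'=O(\hat b^{-1}),
\]
and the bounds hold in $C^1$. So for large $b_*$ the Poincar\'e maps of Lemma \ref{lem:cross} persist, and they have the cross form
\begin{equation}\label{eq:cross}
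(u_{j-1},s_j)=\Psi_{l_{j-1}l_j}(u_j,s_{j-1})+O(\hat b_{j-1}^{-2}),\qquad\chi_j=\chi_{j-1}+O(\hat b_{j-1}^{-1}).
\end{equation}
The remainders are functions of $(u_j,s_{j-1},\chi_{j-1})$, and the bounds again hold in $C^1$. The first right-hand side still lies in $B\times B$, and $t_j-t_{j-1}\asymp1/\hat b_j$.

Fix $\chi_0=(z^0,b_0,0)$. A \emph{realization} of a word $(l_0,\dots,l_k)$ is a solution of the modified equations with initial slow variable $\chi_0$, whose passages $(u_j,s_j)\in B\times B$ through $S_{l_j}$ satisfy \eqref{eq:cross} and $s_0=0$. It is defined for all times, and it also realizes every initial part of the word.

\begin{lem}\label{lem:real}
Every word has a realization. Any two realizations of $(l_0,\dots,l_k)$ satisfy
\[
|t_k-\tilde t_k|\lesssim\hat b_k^{-1},\qquad|z(t)-\tilde z(t)|\lesssim\mu\big(\hat b_k^{-1}+|t-t_k|\big)\quad\text{for }t\ge0,\ |t-t_k|\le1,
\]
with constants independent of the word.
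\end{lem}

\begin{proof}
Fix $u_k\in B$. The variables $(u_{j-1},s_j)_{1\le j\le k}\in(B\times B)^k$ determine the $\chi_j$ recursively. The first equation in \eqref{eq:cross} is then a fixed point problem on $(B\times B)^k$, and Brouwer's theorem solves it.

Denote by $\Delta$ the difference between two realizations. Put $\vartheta=\sqrt\theta$ and
\[
A=\max_j\vartheta^{j-k}\max(|\Delta u_j|,|\Delta s_j|).
\]
We have $\Delta\chi_0=0$ and $|\Delta\chi_j|\le(1+C/b_*)|\Delta\chi_{j-1}|+CA\vartheta^{k-j}/b_*$. Therefore $|\Delta\chi_j|\le CA\vartheta^{k-j}/b_*$, and
\[
\max(|\Delta u_{j-1}|,|\Delta s_j|)\le(\theta+C/b_*)A\vartheta^{k-j}.
\]
Since $\theta+C/b_*<\vartheta$ and $\Delta s_0=0$, the maximum defining $A$ is attained at $\Delta u_k$. Hence $A\le2$.

In particular $|\Delta b_j|\le1$, so we may use the Lipschitz bound $C/\hat b_j$ in the second equation of \eqref{eq:cross}. As $\hat b_j/\hat b_{j-1}=1+O(1/b_*)$,
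\[
|\Delta\chi_j|\lesssim\sum_{i\le j}\hat b_i^{-1}\vartheta^{k-i}\lesssim\hat b_j^{-1}\vartheta^{k-j}.
\]
This contains the estimate of $\Delta t_k$.

Near the $j$-th passage, the vector field is bounded in $C^1$ in the rescaled time $\hat b_jt$. In this time the two solutions pass through points $O(\vartheta^{k-j})$ apart at instants $O(\vartheta^{k-j})$ apart. Thus $|\Delta y(t)|\lesssim\vartheta^{k-j}$ for $t_{j-1}\le t\le t_j$. Gronwall's inequality for the $z$ equation gives, for $t$ as in the statement,
\[
|\Delta z(t)|\lesssim\mu\sum_{j\le k}e^{C(t_k-t_{j-1})}\,\hat b_j^{-1}\vartheta^{k-j}+\mu|t-t_k|.
\]
Since $t_k-t_{j-1}\le C(k-j+1)/b_*$, the sum is $O(\hat b_k^{-1})$ when $b_*$ is large.
\end{proof}

\begin{lem}\label{lem:avg}
Consider a realization with $l_i=\dots=l_k=l$. Suppose that $I=[t_i,t_k]$ has length at most $3$, and that on $I$ the equations are unmodified and $\beta/2\le b\le2\beta$. If $f\in C^1(I\times M)$ and $f_l(t)$ is the average of $f(t,\cdot)$ over $\gamma_l$, then
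\[
\Big|\int_I\big(f(t,y(t))-f_l(t)\big)\,dt\Big|\lesssim\|f\|_{C^1}/\beta.
\]
\end{lem}

\begin{proof}
Let $r_j=\max(|u_j|,|s_j|)$. Since $\Psi_{ll}(0)=0$, for $i<j<k$ we have $r_j\le\theta\max(r_{j-1},r_j,r_{j+1})+C\beta^{-2}$. By induction on the distance to the endpoints,
\[
r_j\le\theta^{\min(j-i,\,k-j)}+C\beta^{-2}.
\]
During $[t_j,t_{j+1}]$ the body makes one turn at distance $O(r_j+\beta^{-2})$ from $\gamma_l$, with speed constant up to a factor $1+O(\beta^{-2})$. The turn lasts a time $O(1/\beta)$. It therefore contributes $O(\|f\|_{C^1}\beta^{-1}(r_j+\beta^{-1}))$ to the integral. There are $O(\beta)$ turns, and summing gives the result.
\end{proof}

\subsection{The inductive step}

\begin{proof}[Proof of Proposition \ref{prop:shadow}]
Choose $b_0$ so that $H_n(z^0)+\mu b_0^2/2=E$. We construct words, each extending the previous one, such that every realization of the $\nu$-th word has the following properties:
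\begin{enumerate}
\item[(a)] its last passage is within $C_1/\beta_\nu$ of the time $\nu h$;
\item[(b)] $|z(\nu h)-z^\nu|\le C_2\,\mu\beta_\nu^{-2/3}$;
\item[(c)] it solves the unmodified equations on $[0,\nu h]$.
\end{enumerate}
The constants are chosen in the order $C_1,C_2,\beta_*$, with $C_2\beta_*^{-2/3}\le1$ and $\beta_*\ge4b_*$. Implicit constants below do not depend on $C_2$ or $\beta_*$. For $\nu=0$ we take a word with one letter.

Suppose that the $\nu$-th word is given, and write $\beta=\beta_\nu$. Note that $\mu\lesssim\beta^{-2}$. By (b), Gronwall's inequality and conservation of energy, every realization satisfies
\begin{equation}\label{eq:rough}
|z(\nu h+t)-\phi^tz^\nu|\lesssim\mu,\qquad b(\nu h+t)^2=\beta^2+O(1)\qquad(0\le t\le3).
\end{equation}
So it remains in the unmodified region, which gives (c) for $\nu+1$. The estimates \eqref{eq:rough} are also those claimed in the proposition. It remains to obtain (a) and (b) for $\nu+1$ when $\nu<N$. By \eqref{eq:chain} we have $\beta_{\nu+1}^2=\beta^2+O(1)$.

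\smallskip
\noindent\emph{Choice of the control.}
Let $\hat z$ be the value of $z(\nu h)$ for one realization. By (a) and Lemma \ref{lem:real}, all the others satisfy
\begin{equation}\label{eq:spread}
|z(\nu h)-\hat z|\lesssim\mu/\beta.
\end{equation}
The points $z^{\nu+1}$ and $\phi^h\hat z$ lie on $\mathcal P$ within $O(\mu)$ of $\phi^hz^\nu$. By \eqref{eq:chain} and (b),
\[
\mu^{-1}(z^{\nu+1}-\phi^h\hat z)=\sigma_\nu Q(\phi^hz^\nu)+\zeta+O(\mu),
\]
where $\zeta$ is tangent to $\mathcal P$ at $\phi^hz^\nu$ and
\[
|\zeta|\le c_1\kappa(z^\nu)+CC_2\beta^{-2/3}\le2c_1\kappa(z^\nu).
\]
The last inequality holds for large $\beta_*$, because $\kappa(z^\nu)\ge\beta^{-3/5}$. Let $l(t)$ be given by Lemma \ref{lem:control} with $K=\lceil\beta^{1/3}\rceil$, and extend it by constants outside $[0,h]$.

\smallskip
\noindent\emph{Extension of the word.}
We add letters one at a time. Take any realization of the current word, and let $\tau$ be the time of its last passage. If $\tau<(\nu+1)h$, append the letter $l(\tau-\nu h)$. Otherwise stop.

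By Lemma \ref{lem:real}, the passage times of any realization of a longer word differ from the times $\tau$ used here by $O(1/\beta)$. So the process stops, and (a) holds for $\nu+1$ with a constant $C_1$ that does not depend on the previous steps.

Moreover, outside $O(K)$ intervals of length $O(1/\beta)$, the interval $[\nu h,(\nu+1)h]$ consists of $O(K)$ runs of a constant letter, and on each run this letter is $l(t-\nu h)$.

\smallskip
\noindent\emph{Estimate of the new error.}
Put $f(t,y)=D\phi^{h-t}\,Y_{V(\cdot,y)-\bar V}(\phi^tz^\nu)$. Its average over $\gamma_l$ is $\xi_l(t)$. We integrate the derivative of $t\mapsto\phi^{h-t}(z(\nu h+t))$ and use \eqref{eq:rough}. For every realization of the new word this gives
\[
z((\nu+1)h)=\phi^h(z(\nu h))+\mu\int_0^hf(t,y(\nu h+t))\,dt+O(\mu^2).
\]
By Lemma \ref{lem:avg}, applied to each run, the integral equals $\int_0^h\xi_{l(t)}(t)\,dt+O(K/\beta)$. With \eqref{eq:spread} and Lemma \ref{lem:control} we obtain
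\[
|z((\nu+1)h)-z^{\nu+1}|\lesssim\mu\big(\beta^{-1}+K\beta^{-1}+K^{-2}+\mu\big)\lesssim\mu\beta_{\nu+1}^{-2/3}.
\]
The implicit constant does not depend on $C_2$, so we may take it as $C_2$. This proves (b) for $\nu+1$.
\end{proof}

\section{Measure estimates and existence of chains}\label{sec:measure}

\begin{lem}\label{lem:bad}
For $|e|\le3\eta$ and $s>0$ we have $\vol_e\{\kappa<s\}\lesssim s^{7/2}$.
\end{lem}

\begin{proof}
Since $7/2<2d=\dim TM$, Fubini's theorem shows that $\prod_{j\ne i}|z_i-z_j|^{-7/2}$ is integrable on $\mathcal S$ for each $i$. By Chebyshev's inequality, $\vol(\mathcal S\cap\{\kappa<s\})\lesssim s^{7/2}$.

To pass to a single level, let $F=\mathcal U_x+\mu\bar V$ and consider the vector field
\[
\dot x_i=\alpha\nabla F(x_i),\qquad\nabla_tv_i=\alpha v_i,\qquad\alpha^{-1}=\sum_im_i\big(|\nabla F(x_i)|^2+|v_i|^2\big).
\]
It is smooth on $\mathcal S$, and $\mathcal H$ increases at unit rate along it. All the $z_i$ again solve one Lipschitz equation, so its flow changes $\kappa$ by a bounded factor. Hence $\vol_e\{\kappa<s\}\lesssim\vol_{e'}\{\kappa<Cs\}$ for $|e'|\le3\eta$. Now integrate in $e'$.
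\end{proof}

Let $\Omega=\bigcup_{\eta/4<e<3\eta}\Sigma_e$. This set is open, connected and invariant under $\phi^t$. On it the light body has speed of order $\mu^{-1/2}$. Put $N_1=\lfloor\eta/(\mu\sigma_*)\rfloor$.

\subsection*{Acceleration and deceleration}

\begin{lem}\label{lem:accel}
There are $\bar\beta\ge\beta_*$ and $\delta>0$ such that, for small $\mu_0$ and all $z^\pm\in\Sigma$, there exist Borel sets $A^\pm\subset\Omega$ of volume at least $3\delta$ with the following properties.
\begin{itemize}
\item Each point of $A^-$ ends a chain of $N_1$ steps with $|z^0-z^-|\le\rho/2$ and $\beta_0=\bar\beta$.
\item Each point of $A^+$ starts a chain of $N_1$ steps with $|z^{N_1}-z^+|\le\rho/2$ and $\beta_{N_1}=\bar\beta$.
\end{itemize}
\end{lem}

\begin{proof}
Let $e_0=\mu\bar\beta^2/2$, and let $A$ be the set of points of $\Sigma_{e_0}$ within $\rho/2$ of $z^-$. Then $\vol_{e_0}(A)\ge c_0$, where $c_0>0$ does not depend on $\bar\beta$ as long as $e_0\le\eta/10$.

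For $\sigma\in[\sigma_*/2,\sigma_*]$ and $z\in A$ put $z^\nu=(\psi^{\mu\sigma}\phi^h)^\nu z$. Then $e_\nu=e_0+\nu\mu\sigma$ and $\beta_\nu^2\ge\bar\beta^2+\nu\sigma_*$. For $\nu\le N_1$, the map $z\mapsto z^\nu$ distorts the measures on the levels by a factor at most $\exp(C\eta)$. The sequence is a chain unless the first inequality in \eqref{eq:chain} fails for some $\nu$. By Lemma \ref{lem:bad}, this excludes a subset of $A$ of measure at most
\[
C\sum_{\nu\ge0}(\bar\beta^2+\nu\sigma_*)^{-21/20}\le C\bar\beta^{-1/10}.
\]
Fix $\bar\beta$ so that this is less than $c_0/2$, and then take $\mu_0$ small.

For each $\sigma$, the endpoints of the remaining sequences form a compact set of measure $\gtrsim1$ in the level $e=e_0+N_1\mu\sigma$. As $\sigma$ varies, $e$ covers an interval of length at least $\eta/3$ inside $(\eta/4,3\eta)$. The union $A^-$ of these sets is compact and has volume $\gtrsim1$.

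The set $A^+$ is obtained in the same way from backward orbits of $\psi^{-\mu\sigma}\phi^h$.
\end{proof}

\subsection*{Growth of the reachable set}

\begin{lem}\label{lem:grow}
For every $\delta>0$ there is $C$ such that the following holds for small $\mu_0$. Let $A,A'\subset\Omega$ be Borel sets with $\vol A\ge\delta$ and $\vol A'\ge3\delta$, and let $N\ge C/\mu$. Then $A'$ has a Borel subset of volume at least $\delta$, each point of which ends a chain of exactly $N$ steps starting in $A$.
\end{lem}

\begin{proof}
Call a point of $\Omega$ good if it satisfies the first inequality in \eqref{eq:chain}. By Lemma \ref{lem:bad}, the other points of $\Omega$ have volume $O(\mu^{21/20})$. Let $A_0=A$, and let $A_{\nu+1}$ be the intersection of $\Omega$ with the union of the open balls with centre $\phi^hz$ and radius $c_1\mu\kappa(z)$, over all good $z\in A_\nu$. Every point of $A_\nu$ ends a chain of $\nu$ steps starting in $A$. The set $L_\nu$ of the centres lies in $A_{\nu+1}$, and
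\begin{equation}\label{eq:loss}
\vol L_\nu\ge\vol A_\nu-C\mu^{21/20}.
\end{equation}

The set $\{\kappa=0\}$ is a finite union of closed submanifolds of codimension $2d$, so it does not disconnect $\Omega$. Choose a compact connected domain $\Omega'\subset\Omega\setminus\{\kappa=0\}$ with smooth boundary and $\vol(\Omega\setminus\Omega')<\delta/4$. For small $\mu_0$ it can be taken independent of $(m,\mu)$. On $\Omega'$ the function $\kappa$ is bounded below. By Lemma \ref{lem:sep}, there is $c>0$ such that $A_{\nu+1}$ contains every point of $\Omega'$ at which
\[
f=\max\Big(0,\ 1-\frac{\operatorname{dist}(\cdot,L_\nu\cap\Omega')}{c\mu}\Big)
\]
is positive. Let $g$ be the volume of $(\Omega'\cap\{f>0\})\setminus L_\nu$.

Suppose that $\delta\le\vol A_\nu\le\vol\Omega-\delta$. Then $\Omega'\cap L_\nu$ and $\Omega'\setminus L_\nu$ both have volume at least $\delta/2$. So either $g\ge\delta/4$, or $f$ takes each of the values $0$ and $1$ on a subset of $\Omega'$ of volume at least $\delta/4$. In the second case the Poincar\'e inequality on $\Omega'$ gives
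\[
\frac\delta4\le\inf_{a\in\R}\int_{\Omega'}|f-a|\le C\int_{\Omega'}|\nabla f|\le\frac{Cg}\mu.
\]
In both cases $g\ge2c'\mu$, with $c'>0$ depending on $\delta$. Together with \eqref{eq:loss} this yields $\vol A_{\nu+1}\ge\vol A_\nu+c'\mu$ for small $\mu_0$.

Thus $\vol A_\nu$ exceeds $\vol\Omega-\delta$ after $O(1/\mu)$ steps. From then on it stays above $\vol\Omega-2\delta$, since it can drop by only $O(\mu^{21/20})$ in one step and increases whenever it is below $\vol\Omega-\delta$. The set $A_N\cap A'$ is therefore as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fin}]
Let $N=\lfloor T\rfloor$ and $h=T/N$. Take a finite $\rho/4$-net in $\Sigma$. Let $A^1,\dots,A^q$ be the intersections of $\Omega$ with the balls of radius $\rho/2$ about its points. After decreasing $\delta$, all of them have volume at least $3\delta$.

Apply Lemma \ref{lem:grow} successively to pass from $A^-$ to $A^1$, then to $A^2,\dots,A^q$, and finally to $A^+$. If $T\ge C/\mu$ with $C$ large, we can do this in exactly $N-2N_1$ steps. Attach the chains of Lemma \ref{lem:accel} at both ends.

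The result is a chain of $N$ steps with $\beta_0=\beta_N=\bar\beta$. It starts within $\rho/2$ of $z^-$, ends within $\rho/2$ of $z^+$, and passes within $3\rho/4$ of every point of $\Sigma$. Proposition \ref{prop:shadow} gives a solution of energy $E$ which follows it to within $O(\mu)$ and stays within $O(\mu)$ of $\mathcal S$. This solution satisfies (1)--(3).
\end{proof}

\section{Infinitely many particles: Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:inf}

Let $Z^\pm$ be states of energy $E$ with configurations $x^\pm\in\mathcal C$. The space $M^\N$ is locally path connected, so $x^-$ and $x^+$ are joined by a path on which $U\le E-2c$, for some $c>0$. Changing the positions of all the particles with index $i\ge n_0$ changes $U$ by $O(\sum_{i\ge n_0}m_i)$. Hence, for large $n_0$:
\begin{itemize}
\item[$(*)$] for every finite partition in which $1,\dots,n_0-1$ are singletons, any two cluster configurations that agree with $x^-$ and $x^+$ respectively in these coordinates are joined by a path of cluster configurations on which $U\le E-c$.
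\end{itemize}
Over such a path, an energy level above $E-c$ is a bundle of connected spheres. So cluster states over the two endpoints, with a common energy above $E-c$, lie in the same component of their level.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $E\notin\mathcal E$, and choose $Z^-\in A$ and $Z^+\in A'$ with $x^\pm\in\mathcal C$. Replace $z_i^\pm$ by $(x_n^\pm,0)$ for all $i\ge n$, and then multiply the velocities by the factor which restores the energy $E$. As $n\to\infty$ this factor tends to $1$, and the new states tend to $Z^\pm$ in $\mathcal X_w$.

Fix $n\ge n_0$ so large that the new states lie in $A$ and $A'$, with configurations in $\mathcal C$. By $(*)$ they define points $z^\pm$ in one component of a regular level of the $n$-th truncation.

Let $\rho>0$, and let $C,\mu_0$ be given by Theorem \ref{thm:fin}. For large $j$, remove particle $j$ from the last cluster and use it as the light body, with $\mu=m_j<\mu_0$. The mass of that cluster changes by $m_j$, which the theorem allows. By Section \ref{sec:clusters}, for every $T\ge C/m_j$ we obtain an orbit of $\Phi^t$ with energy $E$. Its states at times $0$ and $T$ are within
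\[
\max(\rho,\ C'/w_j)
\]
of the two truncated states, where $C'$ does not depend on $j$. Choose first $\rho$ small and then $j$ large. The two states then have configurations in $\mathcal C$, and they lie in $A$ and $A'$. This proves mixing.

The shell is complete and separable. For each set $A'$ in a countable base and each $k\in\N$, the set $\bigcup_{T>k}\Phi^{-T}(A')$ is open and dense. Every point in the intersection of these sets has the whole shell as its $\omega$-limit set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cascade}]
The shell contains states in which $U$ is arbitrarily close to $\inf_{\mathcal C}U$ and only particle $i$ moves. This gives the formula for the upper limit. Since $m_iw_i^2\to0$, it also shows that the shell, and hence every dense orbit, is unbounded. The remaining claims follow because the points with dense forward orbit are dense.
\end{proof}

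\begin{proof}[Proof of Theorem \ref{thm:B}]
The pairs $(z_i^-,z_i^+)$ lie in a compact set. Given $\rho'>0$, partition $\N$ into the singletons $1,\dots,n_0-1$ and finitely many further classes, on each of which these pairs vary by less than $\rho'$. Give all the members of a class the two states of one representative. The resulting cluster states have energies $E+O(\rho')$.

By Sard's theorem the cluster Hamiltonian has a regular value $E'$ with $|E'-E|<\rho'$. The kinetic energies of $Z^\pm$ are positive, so we can make both energies equal to $E'$ by multiplying the velocities by factors $1+O(\rho')$. For small $\rho'$ the new states are within $\rho/2$ of $Z^\pm$ in the supremum norm, and by $(*)$ they lie in one component of their level.

Every sufficiently large $j$ belongs to an infinite class. Remove it from that class, and apply Theorem \ref{thm:fin} with $\mu=m_j$ and with $\rho/2$ in place of $\rho$.
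\end{proof}

\section{Applications}\label{sec:ex}

\subsection{Generic potentials}

\begin{proof}[Proof of Theorem \ref{thm:C}(1)]
Let $\Gamma$ be the set of periodic orbits of a horseshoe. Let $\mathcal N$ be the span of the differences of their normalized arclength measures on $M$. Geometrically distinct closed geodesics meet in finitely many points, so $\mathcal N$ is infinite-dimensional. For $\nu\in\mathcal N$ write $V\nu=\int V(\cdot,y)\,d\nu(y)$. For $f\in C^\infty(M)$ and $k\ge1$, the set
\[
O_{f,k}=\{V\in\mathcal V\colon\|V\nu+c-f\|_{C^k}<1/k\ \text{ for some }\nu\in\mathcal N,\ c\in\R\}
\]
is open. A potential which lies in $O_{f,k}$ for all $k$, and for all $f$ in a countable dense set, is admissible. So it suffices to show that $O_{f,k}$ is dense.

Put $[f,g](x,y)=(f(x)-f(y))(g(x)-g(y))$. The map
\[
F\mapsto\tfrac12\big(F(x,y)+F(y,x)-F(x,x)-F(y,y)\big)
\]
is a continuous projection of $C^\infty(M\times M)$ onto $\mathcal V$, and it sends $f\otimes g$ to $-\frac12[f,g]$. Hence finite sums of such brackets are dense in $\mathcal V$.

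Let $V$ be such a sum. It has finite rank, so some nonzero $\nu\in\mathcal N$ satisfies $V\nu=0$ and $\nu(f)=0$. Choose $g$ with $\nu(g)=-1$. Since $\nu(1)=0$, we have $[f,g]\nu=f+\nu(fg)$. Therefore $V+s[f,g]\in O_{f,k}$ for every $s\ne0$.

On a torus, the same argument with trigonometric polynomials $f,g$ applies in the Fr\'echet space of entire potentials.
\end{proof}

\subsection{Softened gravity in negative curvature}

\begin{proof}[Proof of Theorem \ref{thm:C}(2)]
The geodesic flow is a transitive Anosov flow, so its periodic orbits form a heteroclinic family. Let $\lambda$ be a finitely supported distribution which annihilates the constants and all $V_\gamma-V_{\gamma'}$. The smooth function $y\mapsto\lambda(V(\cdot,y))$ then has the same average over all closed geodesics.

In negative curvature, a smooth function with zero integral over every closed geodesic vanishes \cite{CS}. So our function is constant, and $(\lambda\otimes\lambda)(V)=0$. Now
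\[
(1+|x-y|^2)^{-1/2}=\pi^{-1/2}\int_0^\infty e^{-s}e^{-s|x-y|^2}s^{-1/2}\,ds,
\]
and Gaussians have positive Fourier transforms. It follows that the Fourier transform of $\lambda$, regarded as a distribution on $\R^D$, vanishes. Thus $\lambda=0$.
\end{proof}

\subsection{Example: KAM tori inside mixing energy levels}
On $\mathbb T^2$, with angles $(q_1,q_2)$, take $W=0$ and the metric
\[
\big(1+a(1-\cos q_1)(1+a'\cos q_2)\big)(dq_1^2+dq_2^2),\qquad0<a'\ll a\ll1.
\]
By the Maupertuis principle, its geodesics are the orbits of energy $1/2$ of the Hamiltonian
\[
\tfrac12|p|^2-\tfrac a2(1-\cos q_1)(1+a'\cos q_2).
\]
This is Poincar\'e's pendulum coupled to a rotator. The Melnikov potential of the hyperbolic orbit $q_1=p_1=0$, $p_2=1$ is a nonzero multiple of the cosine of the phase. So there is a transverse homoclinic orbit, and hence a horseshoe. By Theorem \ref{thm:C}, a generic entire $V$ is admissible.

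The metric is also close to the flat one. By Kolmogorov's theorem, its geodesic flow has a non-degenerate Diophantine invariant torus, which is property \textbf{P1} of \cite{DFP}. For $m_i=e^{-i}$ and small $\varepsilon>0$, the theorem on infinite couplings in \cite[Section 1.2]{DFP} gives uncountably many full-dimensional invariant tori near the infinite product of this torus.

The energies of these tori are bounded away from zero, while $\max U=O(\varepsilon)$. So each of them lies in an energy level on which the flow is topologically mixing. The tori have bounded velocities, hence are compact in $\mathcal X_w$, and by Corollary \ref{cor:cascade} all of them are Lyapunov unstable there.

\subsection{Example: An integrable uncoupled system}
Bolsinov and Taimanov \cite{BoT} constructed an analytic metric on the mapping torus of a hyperbolic automorphism of $\mathbb T^2$ whose geodesic flow is Liouville integrable by smooth integrals. The geodesics orthogonal to the fibres form a hyperbolic set, on which the flow is a suspension of the automorphism or of its inverse. So Theorem \ref{thm:C}(1) applies.

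For this metric and $W=0$, the system \eqref{eq:H} with $\varepsilon=0$ is a product of integrable systems. For generic $V$ it is topologically mixing on the shells of Theorem \ref{thm:A} for every $\varepsilon\ne0$.

\appendix
\section{The flow on the weighted phase space}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:flow}]
The force in \eqref{eq:newton} is bounded by a constant $F$, so every solution satisfies
\begin{equation}\label{eq:speed}
\big||v_i(t)|-|v_i(0)|\big|\le F|t|.
\end{equation}

\emph{Uniqueness.} Consider two solutions with the same initial state, for $0\le t\le1$. Put
\[
s_i=1+F+|v_i(0)|,\qquad\Delta_i=|x_i-\tilde x_i|+|v_i-\tilde v_i|/s_i,\qquad\Delta=\sum_jm_j|x_j-\tilde x_j|.
\]
In $\R^D$ the equation reads $\ddot x_i=\mathrm{II}_{x_i}(v_i,v_i)-\nabla\mathcal U_x(x_i)$, where $\mathrm{II}$ is the second fundamental form. Hence $\Delta_i(t)\le C\int_0^t(s_i\Delta_i+\Delta)$, and so $\Delta_i(t)\le Ce^{Cs_i}\int_0^t\Delta$. Since $w$ is slow, $\sum m_ie^{Cs_i}<\infty$. Therefore $\Delta(t)\le C'\int_0^t\Delta$, and $\Delta=0$.

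\emph{Existence and continuity.} Suppose that $Z^k\to Z$ in $\mathcal X_w$ and that each $Z^k$ has a global solution. By the Arzel\`a--Ascoli theorem, a subsequence converges in each coordinate, locally uniformly in time, to a solution starting at $Z$. By \eqref{eq:speed} and $w_i\to\infty$, the convergence holds in $\mathcal X_w$. Cluster states are dense and have global solutions. This gives existence and, with uniqueness, continuity of the flow. The function $H$ is continuous and is conserved along cluster solutions, hence along all solutions.

\emph{Invariance of the shells.} Let $H=E$ and $x(0)\in\mathcal C$. The configuration stays in $\mathcal C$ as long as $U<E$. If $U=E$ at some time $t_0$, then all the velocities vanish, and by uniqueness $x(t_0+t)=x(t_0-t)$. So the solution retraces its path and stays in $\Sigma(E,\mathcal C)$. By continuity of the flow, the whole shell is invariant.
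\end{proof}

\end{document}
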